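# Pure free resolutions over Koszul algebras and Betti cones in minimal multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sam and VandeBogert constructed pure free resolutions over quadric hypersurface rings of odd rank in characteristic 0. Using Hecke algebras, we construct them over every Cohen–Macaulay Koszul algebra, over any field. We then prove the full analogue of the Boij–Söderberg conjectures for Cohen–Macaulay algebras of minimal multiplicity, which include all quadric hypersurface rings. With one further computation, this determines the cone of Betti tables for every ring on the Eisenbud–Herzog list of rings of finite Cohen–Macaulay type.

## 1. Introduction

Boij–Söderberg theory has two halves: the construction of pure free resolutions, and the decomposition of arbitrary Betti tables into pure ones. This article carries both beyond polynomial rings. Both come from complexes over the ring $\mathbf k[x_1,\dots,x_r,\theta]/(\theta^2)$, together with an exact functor that moves them to other rings.

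Throughout, $\mathbf k$ is any field, algebras are commutative and standard graded, and modules over them are graded and finitely generated. We write $\beta_{i,j}(M)=\dim \operatorname{Tor}^A_i(M,\mathbf k)_j$.

### 1.1. Pure free resolutions

A minimal free resolution is **pure** with **degree sequence** $d_0,d_1,\dots$ if its $i$th term is generated in degree $d_i$. It is **linear** if $d_i=d_0+i$. Over polynomial rings, pure resolutions were constructed by Eisenbud, Fløystad and Weyman [EFW] in characteristic 0, and by Eisenbud and Schreyer [ES] in general. Flat base change then gives finite pure resolutions over every Cohen–Macaulay algebra, so the difficulty lies with infinite ones.

Sam and VandeBogert [SV, Theorem 1.4] realized every sequence $d_0<\dots<d_r<d_r+1<\cdots$ over an $r$-dimensional quadric hypersurface ring, provided the quadric has odd rank and the characteristic is 0. Their method rests on an equivariant total positivity that can fail in even rank. Our first result removes both restrictions and applies to many more rings.

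**Theorem 1.1.** *Let $A$ be a Cohen–Macaulay algebra of dimension $r$ over which some module has an infinite linear resolution. For instance, $A$ can be any Cohen–Macaulay Koszul algebra other than a polynomial ring. Then for all integers $d_0<\dots<d_r$, there is a finite length $A$-module having a pure resolution with degree sequence*
$$d_0,\ d_1,\ \dots,\ d_r,\ d_r+1,\ d_r+2,\ \dots.$$

The hypothesis on linear resolutions is necessary, as one sees by taking the $r$th syzygy of such a module. The theorem also covers all Veronese rings, for which the general case was left open in [SV, §6.3].

### 1.2. The cone of Betti tables

A Cohen–Macaulay algebra $A$ has **minimal multiplicity** if its Hilbert series is $(1+ct)/(1-t)^r$. We always assume $c\ge1$, since $c=0$ gives a polynomial ring. Quadric hypersurface rings are the case $c=1$. Other examples are the coordinate rings of rational normal scrolls and of the Veronese surface.

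We use two families of **pure tables**.

- For $0\le s\le r$ and $d_0<\dots<d_s$, the table $\pi(d_0,\dots,d_s)$ has entries $\beta_{i,d_i}=\prod_{l\ne i}|d_l-d_i|^{-1}$.
- For $d_0<\dots<d_r$, the infinite table $\pi^\infty(d_0,\dots,d_r)$ has the degree sequence in Theorem 1.1. Its entries are the numbers $\sigma_{\lambda^{(i)}}(c)$ given by (3.2) and (3.3).

We attach to each a **label** of length $r+1$:
$$\begin{aligned}
\pi^\infty(d_0,\dots,d_r)&\mapsto(d_0,\dots,d_{r-1},d_r),\\
\pi(d_0,\dots,d_r)&\mapsto(d_0,\dots,d_{r-1},d_r+\tfrac12),\\
\pi(d_0,\dots,d_s)&\mapsto(d_0,\dots,d_s,\infty,\dots,\infty)\qquad(s<r).
\end{aligned}$$
Labels are ordered termwise.

**Theorem 1.2.** *Let $A$ be a Cohen–Macaulay algebra of minimal multiplicity.*

1. *Each pure table is a positive multiple of the Betti table of a Cohen–Macaulay $A$-module.*
2. *The Betti table of any $A$-module is, in a unique way, a positive rational combination of pure tables whose labels form a chain.*

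*The extremal rays of the cone of Betti tables are exactly those spanned by the pure tables. In particular, the cone depends only on $r$ and $c$.*

For polynomial rings, the corresponding statement was conjectured in [BS1] and proved in [ES, BS2]. The following parts of Theorem 1.2 were known.

- In dimension at most one, the cone was found in [BBEG] for binary quadrics, in [GS] for three points, and in [AK] in general.
- Kummini and Sam [KS] treated Cohen–Macaulay modules over rational normal curves.
- In any dimension, modules of finite projective dimension are treated in [IMW], and maximal Cohen–Macaulay modules in [AJK].

To our knowledge, the full cone was not known for any singular algebra of dimension at least two. Theorem 1.2 answers [KS, Question 1] affirmatively, and the proof supplies the interpretation of the facets requested in [KS, Question 2].

The program in [SV] concerns rings of finite Cohen–Macaulay representation type. We complete it.

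**Corollary 1.3.** *Let $\mathbf k$ be algebraically closed of characteristic 0, and let $A$ be Cohen–Macaulay of finite Cohen–Macaulay type. The cone of Betti tables over $A$ is spanned by an explicit list of tables of pure resolutions, with one exception: for $A\cong\mathbf k[x,y]/(xy(x+y))$, the shifts of $\beta(\mathbf k)$ must be added.*

### 1.3. Future directions

Unlike the resolutions in [SV], ours are not constructed to be equivariant for an orthogonal group, and we realize each table only up to a multiple. We also do not classify the algebras whose cone is spanned by tables of pure resolutions. Necessary conditions are given in [AJK]. Intersections of two quadrics seem to be the natural next case.

### 1.4. Outline

§2 collects facts about minimal multiplicity and Hecke algebras.

§3 constructs two families of complexes over $\mathbf k[x_1,\dots,x_r,\theta]/(\theta^2)$. The first is a Hecke deformation of the $\mathbb Z/2$-graded complexes of [EFW], and its exactness is checked by Pieri's rule as in [SW]. The second is an analogue of the linear monads of [ES]. The deformation is what makes every characteristic accessible.

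§4 transfers these complexes to other rings and proves Theorem 1.1.

§5 proves Theorem 1.2. The shape of the functionals is taken from [ES], their treatment by a filtration is in the spirit of [EE], and the convex geometry follows [BS1, BBEG]. The order on labels extends those in [BBEG, KS].

§6 treats binary cubics and proves Corollary 1.3.

## 2. Preliminaries

### 2.1. Change of field

Extending the field preserves Betti tables. Restricting scalars along a finite extension multiplies them by its degree. So in proving our theorems we may assume that the Cohen–Macaulay algebra $A$ has a linear system of parameters $x_1,\dots,x_r$. Put $S=\mathbf k[x_1,\dots,x_r]$. Then $A$ is free over $S$, and so is the syzygy module $\Omega^iM$ for every $M$ and every $i\ge r$.

### 2.2. Minimal multiplicity

**Lemma 2.1.** *If $A$ has minimal multiplicity, then every $A$-module satisfies*
$$\beta_{r+1,j+1}\le c\,\beta_{r,j},\qquad \beta_{i+1,j+1}=c\,\beta_{i,j}\quad(i>r).$$

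*Proof.* Let $B=A/(x_1,\dots,x_r)$. Its maximal ideal $\mathfrak n$ has dimension $c$ and square zero. If $F$ is the minimal resolution of $M$, then $F_{\ge r}\otimes B$ is the minimal resolution of $\Omega^rM\otimes B$. Its first syzygy lies in $\mathfrak n(F_r\otimes B)$, so it is a sum of shifts of $\mathbf k$. The resolution of $\mathbf k$ over $B$ is linear with ranks $c^i$. ∎

In particular, every infinite pure resolution over such a ring has a degree sequence as in Theorem 1.1. The algebra $A$ is Koszul, because $B$ is Koszul and the $x_i$ form a regular sequence of linear forms [Fr].

### 2.3. Hecke algebras

Let $K=\mathbf k(\xi)$, where $\xi$ is an indeterminate. The Hecke algebra $H_n$ over $K$ has generators $T_1,\dots,T_{n-1}$, subject to the braid relations and $(T_i-\xi)(T_i+1)=0$. We use Hoefsmit's seminormal form, with a rescaled basis; see [Ra] or [Mat, Chapter 3].

The algebra $H_n$ is split semisimple, with simple right modules $X_\nu$ indexed by the partitions of $n$. The module $X_\nu$ has a basis $v_P$ indexed by the standard tableaux of shape $\nu$, and
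$$v_PT_i=a\,v_P+(\xi-a)\,v_{s_iP},\qquad a=\frac{\xi-1}{1-\xi^{\operatorname{ct}(i)-\operatorname{ct}(i+1)}}.\tag{2.1}$$
Here $\operatorname{ct}(i)$ is the column index minus the row index of the box containing $i$. The tableau $s_iP$ is obtained by swapping $i$ and $i+1$, and $v_{s_iP}=0$ if it is not standard. When it is standard, $a\neq\xi$.

The same formula defines a module $X_D$ for each skew shape $D$. Splitting a tableau after the entry $m$ gives $X_\nu=\bigoplus_{|\mu|=m}X_\mu\otimes X_{\nu/\mu}$ over $H_m\otimes H_{n-m}$.

**Lemma 2.2.** *Let $D$ be a skew shape.*

1. *The largest quotient of $X_D$ on which every $T_i$ acts by $\xi$ is zero unless $D$ is a horizontal strip. In that case it is one-dimensional, given by $v_P\mapsto1$.*
2. *The subspace of $X_D$ on which every $T_i$ acts by $-1$ is zero unless $D$ is a vertical strip. In that case it is spanned by one vector, all of whose coordinates are nonzero.*

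*Proof.* The two dimensions are the ranks of idempotent matrices over the domain obtained from $\mathbb Z[\xi^{\pm1}]$ by inverting $1+\xi+\dots+\xi^{l-1}$ for small enough $l$ (those up to the size of a partition containing $D$). They can therefore be computed over $\mathbb Q$ at $\xi=1$, where Pieri's rule applies.

In a horizontal strip, $s_iP$ fails to be standard only when $i$ and $i+1$ share a row, and then $a=\xi$. So (2.1) shows that $v_P\mapsto1$ is the quotient in (1).

For (2), suppose a common eigenvector has coordinate zero at $P$. By (2.1), it has coordinate zero at every standard $s_iP$. Such moves connect all standard tableaux of shape $D$, so the vector is zero. ∎

For an $H_n$-module $Z$ and $m\le n$, define the $H_m$-module
$$Z_{[m]}=Z\Big/\sum_{m<i<n}Z(T_i-\xi),$$
and put $Z_{[m]}=0$ for $m>n$. By Lemma 2.2,
$$(X_\nu)_{[m]}=\bigoplus_{|\mu|=m,\ \nu/\mu\text{ horizontal strip}}X_\mu.\tag{2.2}$$
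For $m'\le m$, the quotient map $(X_\nu)_{[m]}\to(X_\nu)_{[m']}$ restricts a tableau to its first $m'$ entries. The result is read as zero if its shape does not occur in the target.

## 3. Complexes over a double hyperplane

Let $\Lambda=S[\theta]/(\theta^2)$, with all variables in degree 1. It has a second grading, called **weight**, in which $\theta$ has weight 1 and the $x_i$ have weight 0. In this section we work over $K$, except at the end of the proof of Proposition 3.1.

### 3.1. Schur functors

Let $V=\Lambda_1$, with ordered basis $x_1<\dots<x_r<\theta$. Let $T_i$ act on factors $i$ and $i+1$ of $V^{\otimes n}$ by
$$\begin{aligned}
x_j\otimes x_j&\mapsto\xi\,x_j\otimes x_j,&\qquad \theta\otimes\theta&\mapsto-\theta\otimes\theta,\\
z\otimes z'&\mapsto\xi\,z'\otimes z,& z'\otimes z&\mapsto z\otimes z'+(\xi-1)\,z'\otimes z,
\end{aligned}$$
where $z<z'$ are basis vectors. This is a super version of the action associated with the quantum group of Dipper and Donkin [DD].

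These formulas define a right $H_n$-module. Indeed, the rearrangements of a weakly increasing word span the module induced from a one-dimensional representation of a parabolic subalgebra. The basis is $\xi^{-\ell(w)}\otimes T_w$, where $w$ runs over the minimal coset representatives.

The image of $T_1-\xi$ on $V\otimes V$ is spanned by $\theta\otimes\theta$ and the tensors $z\otimes z'-z'\otimes z$. These are the relations of the *undeformed* ring $\Lambda$. Hence
$$(V^{\otimes n})_{[m]}=V^{\otimes m}\otimes\Lambda_{n-m}.$$

For an $H_m$-module $Y$, put $\mathbb S(Y)=\operatorname{Hom}_{H_m}(Y,V^{\otimes m})$. We place it in degree $m$ and grade it by weight. Write $\mathbb S_\nu=\mathbb S(X_\nu)$. Since $V^{\otimes n}=\bigoplus_\nu\mathbb S_\nu\otimes X_\nu$, we have
$$(\mathbb S(Y)\otimes\Lambda)_n=\operatorname{Hom}_{H_m}\big(Y,(V^{\otimes n})_{[m]}\big)=\bigoplus_{|\nu|=n}\mathbb S_\nu\otimes\operatorname{Hom}_{H_m}\big(Y,(X_\nu)_{[m]}\big).\tag{3.1}$$

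Suppose that $m'\le m$ and that $Y'\subseteq Y$ is an $H_{m'}$-submodule. Restricting to $Y'$ and passing from $[m]$ to $[m']$ defines a map
$$\mathbb S(Y)\otimes\Lambda\to\mathbb S(Y')\otimes\Lambda.$$
It multiplies the last $m-m'$ tensor factors into $\Lambda$, so it is $\Lambda$-linear and preserves weights. It also respects the decomposition (3.1).

Let $\sigma_\nu(y)$ be the generating polynomial of the weights of $\mathbb S_\nu$. By (2.2) and (3.1), the $\sigma_\nu$ obey Pieri's rule. So $s_\nu\mapsto\sigma_\nu$ is the specialization of symmetric functions with $\sum h_nt^n\mapsto(1+yt)/(1-t)^r$. By [Mac, I.5],
$$\sigma_\nu(y)=\sum_{\nu/\mu\text{ vertical strip}}s_\mu(1^r)\,y^{|\nu/\mu|},\tag{3.2}$$
where $s_\mu(1^r)$ is the Schur polynomial in $r$ variables evaluated at $(1,\dots,1)$. In particular, $\mathbb S_\nu\ne0$ if $\nu_{r+1}\le1$.

### 3.2. Pure resolutions

Fix $d_0<\dots<d_r$, and put $d_i=d_r+i-r$ for $i>r$. Let $e_i=d_i-d_{i-1}$. Following [EFW], define
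$$\lambda_j=\sum_{l>j}(e_l-1),\qquad\alpha_j=\lambda_j+e_j,\qquad\lambda^{(i)}=(\alpha_1,\dots,\alpha_i,\lambda_{i+1},\lambda_{i+2},\dots).\tag{3.3}$$
Note that $\alpha_{j+1}=\lambda_j+1$. The partition $\lambda^{(r)}$ has exactly $r$ rows, and $\lambda^{(i)}=(\lambda^{(r)},1^{i-r})$ for $i\ge r$. So every $\sigma_{\lambda^{(i)}}$ is nonzero. In (3.2) all boxes below row $r$ must be removed, which gives
$$\sigma_{\lambda^{(i+1)}}=y\,\sigma_{\lambda^{(i)}}\qquad(i\ge r).\tag{3.4}$$

**Proposition 3.1.** *Over $\mathbf k$, there is a finite length bigraded $\Lambda$-module with a pure resolution $G$ of degree sequence $(d_i)$. For some integer $N\ge1$ independent of $i$, the weights of the generators of $G_i$ have generating polynomial $N\sigma_{\lambda^{(i)}}(y)$.*

*Proof.* First work over $K$. Put $G_i=\mathbb S_{\lambda^{(i)}}\otimes\Lambda$, with one overall shift of degrees. Embed $X_{\lambda^{(i-1)}}$ in $X_{\lambda^{(i)}}$ by appending $e_i$ boxes to row $i$ of each tableau. This gives maps $G_i\to G_{i-1}$.

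Fix $\nu$. By (2.2), the multiplicity space of $\mathbb S_\nu$ in (3.1) for $G_i$ is $K$ if $\nu/\lambda^{(i)}$ is a horizontal strip, and is zero otherwise. When two consecutive multiplicity spaces are nonzero, the map between them is the identity. Let $I$ be the set of indices $i$ for which the space is nonzero. Then $i\in I$ exactly when
$$\nu_1\ge\alpha_1\ge\nu_2\ge\dots\ge\nu_i\ge\alpha_i\ge\nu_{i+1}\ge\lambda_{i+1}\ge\nu_{i+2}\ge\lambda_{i+2}\ge\cdots.$$

If $i\in I$, then $\nu_{i+2}<\alpha_{i+2}$, so $I$ contains no index greater than $i+1$. If moreover $\nu_{i+1}\ge\alpha_{i+1}$, then $i+1\in I$. If instead $\nu_{i+1}<\alpha_{i+1}$ and $i>0$, then $\nu_{i+1}\le\lambda_i$, so $i-1\in I$.

Thus $I$ is empty, or consists of two consecutive indices, or equals $\{0\}$. In the last case $\nu/\lambda^{(0)}$ is a horizontal strip and $\nu_1<\alpha_1$, which happens for only finitely many $\nu$. Hence $G$ is a complex and resolves a finite length module. It is minimal for degree reasons.

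To descend to $\mathbf k$, invert one element of $\mathbf k[\xi]$ to get a ring $R$ over which the bigraded complex $G_{r+2}\to\dots\to G_0$

- is defined,
- is exact in homological degrees $1,\dots,r+1$, and
- has a cokernel that is finite and free over $R$.

These properties persist modulo a maximal ideal of $R$. We obtain a finite length module whose minimal resolution has the required terms in homological degrees at most $r+1$.

Now $\Lambda$ has minimal multiplicity with $c=1$, and the proof of Lemma 2.1 respects weights. So each later term is the previous one shifted by the degree and weight of $\theta$, in agreement with (3.4). Finally, restrict scalars from the residue field, which is finite over $\mathbf k$. ∎

### 3.3. Linear complexes

The next complexes follow the pattern of Bott's theorem on projective space.

**Proposition 3.2.** *Let $r\ge1$, let $z_1<\dots<z_r$ be integers, and put $z_0=-\infty$. Over $K$, there is a complex $E^0\to\dots\to E^{r-1}$ of finite free bigraded $\Lambda$-modules with non-negative weights such that $E^p$ is generated in degree $r-z_r-p$ and*
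$$H^p(E)_{-j}\ne0\iff z_p<j<z_{p+1}\qquad(0\le p<r).$$

*Proof.* Put $\lambda_i=z_r-r+i-z_i$ for $1\le i\le r$. This is a partition with $\lambda_r=0$. Let $m=|\lambda|$. For $0\le p\le m$, let $Y_p\subseteq X_\lambda$ be the $H_{m-p}$-submodule on which $T_i$ acts by $-1$ for all $m-p<i<m$. Put $Y_p=0$ for $p>m$.

By Lemma 2.2, $Y_p=\bigoplus X_\mu$, summed over the $\mu$ for which $\lambda/\mu$ is a vertical strip of size $p$. In particular, $Y_p=0$ for $p\ge r$. The same lemma describes the inclusion $Y_{p+1}\subseteq Y_p$. Its component $X_{\mu'}\to X_\mu$ is a nonzero multiple of the standard inclusion if $\mu'\subset\mu$, and is zero otherwise.

Put $E^p=\mathbb S(Y_p)\otimes\Lambda$, with one overall shift of degrees and with the maps from §3.1. The composite $E^p\to E^{p+2}$ vanishes, because $T_{m-p-1}$ acts by $-1$ on $Y_{p+2}$ and by $\xi$ on $(V^{\otimes n})_{[m-p-2]}$.

Fix $\nu$. The complex of multiplicity spaces of $\mathbb S_\nu$ has a basis indexed by the $\mu$ such that $\lambda/\mu$ is a vertical strip and $\nu/\mu$ is a horizontal strip. Equivalently,
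$$\mu_i\in I_i:=\{\lambda_i-1,\lambda_i\}\cap[\nu_{i+1},\nu_i]\qquad\text{for all }i\ge1.$$
The coefficient of $\mu'$ in the differential of $\mu$ is nonzero exactly when $\mu'$ is obtained from $\mu$ by removing one box. If some $I_i$ is empty, this complex is zero. If some $I_i$ has two elements, it is the mapping cone of an isomorphism, so it is exact.

Suppose every $I_i$ has one element. If $I_i=\{\lambda_i-1\}$, then $\nu_i=\lambda_i-1$. If $I_i=\{\lambda_i\}$, then $\nu_{i+1}=\lambda_i$. The second case at $i$ cannot be followed by the first at $i+1$, since $\lambda_i\ge\lambda_{i+1}$. So for some $p$,
$$\nu=(\lambda_1-1,\dots,\lambda_p-1,h,\lambda_{p+1},\lambda_{p+2},\dots),\qquad\lambda_p>h\ge\lambda_{p+1},$$
where $\lambda_0=\infty$.

Conversely, each such $\nu$ contributes one copy of $\mathbb S_\nu$ to $H^p(E)$. This copy is nonzero, since $\nu$ has at most $r$ rows. It lies in degree $-j=h+r-z_r-p$, and the inequalities on $h$ become $z_p<j<z_{p+1}$. ∎

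## 4. Pure free resolutions over Koszul algebras

The observation behind this section is that the differential of a linear resolution behaves like the variable $\theta$.

### 4.1. The functor $\Psi$

Let $A$ be as in Theorem 1.1. Taking an $r$th syzygy, we obtain a module $L$ that is free over $S$ and has an infinite linear resolution
$$\cdots\xrightarrow{\partial}W_2\xrightarrow{\partial}W_1\xrightarrow{\partial}W_0.$$
Regrade so that each $W_a=A^{n_a}$ is generated in degree 0 and $\partial$ has degree 1. All $n_a$ are positive. Each $L_a=\operatorname{coker}(W_{a+1}\to W_a)$ is a nonzero finite free $S$-module.

Give $W_a$ weight $-a$. Then $W=\bigoplus_aW_a$ is a bigraded $\Lambda$-module, with $x_i$ acting by multiplication and $\theta$ acting by $\partial$. This action commutes with that of $A$. For a bigraded $\Lambda$-module $N=\bigoplus_{a\ge0}N^a$ with non-negative weights $a$, define the $A$-module
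$$\Psi(N)=\text{the weight 0 part of }N\otimes_\Lambda W.$$

**Lemma 4.1.**

1. *If $N$ is free on one generator of degree $j$ and weight $a\ge0$, then $\Psi(N)=A(-j)^{n_a}$.*
2. *There is a natural isomorphism of graded $S$-modules $\Psi(N)\cong\bigoplus_{a\ge0}N^a\otimes_SL_a$. In particular, $\Psi$ is exact.*

*Proof.* Part (1) is immediate. For (2), split the sequences $0\to L_{a+1}(-1)\to W_a\to L_a\to0$ over $S$. This gives an isomorphism of $\Lambda$-modules
$$W\cong L_0\oplus\bigoplus_{a\ge1}\Lambda\otimes_SL_a,$$
where $L_a$ has weight $-a$ and $\theta L_0=0$. The summand with index $a\ge1$ contributes $N^a\otimes_SL_a$. The first summand contributes $(N/\theta N)^0\otimes_SL_0$. This equals $N^0\otimes_SL_0$, because $N$ has no negative weights. ∎

*Proof of Theorem 1.1.* Apply $\Psi$ to the resolution $G$ of Proposition 3.1. By Lemma 4.1, $\Psi(G)$ is a free resolution of a finite length module. Its $i$th term is nonzero and generated in degree $d_i$. It is minimal because the $d_i$ are strictly increasing. ∎

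### 4.2. Minimal multiplicity

**Corollary 4.2.** *Suppose that $A$ has minimal multiplicity.*

1. *A positive multiple of $\pi^\infty(d_0,\dots,d_r)$ is the Betti table of a finite length $A$-module.*
2. *There is a complex $E$ of finite free $A\otimes K$-modules having the generator degrees and the pattern of homology in Proposition 3.2.*

*Proof.* Take $L=\Omega^{r+1}\mathbf k$. It has an infinite linear resolution, since $A$ is Koszul and singular. By the proof of Lemma 2.1, $n_a=n_0c^a$, and $L_a\otimes_S\mathbf k$ is concentrated in degree 0. So $L_a\cong S^{n_a}$.

The rank of $\Psi(G_i)$ is therefore $Nn_0\,\sigma_{\lambda^{(i)}}(c)$, which proves (1). By Lemma 4.1(2), $N'$ and $\Psi(N')$ are nonzero in the same degrees for every $N'$. Applying $\Psi$ to the complex of Proposition 3.2 proves (2). ∎

*Proof of Theorem 1.2(1).* It remains to treat $\pi(d_0,\dots,d_s)$. By [ES, Theorem 0.1], a multiple of it is the Betti table of a finite length $\mathbf k[x_1,\dots,x_s]$-module. Extending scalars along the flat map to $A$ gives a Cohen–Macaulay module of codimension $s$ with the same table. ∎

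**Example 4.3.** Take $r=3$, $c=1$ and $(d_0,\dots,d_3)=(0,1,2,4)$. The partitions $\lambda^{(i)}$ are $(1,1)$, $(2,1)$, $(2,2)$, $(2,2,2)$, $(2,2,2,1),\dots$. So over any quadric in four variables there is a resolution of a finite length module whose ranks are a multiple of those in
$$\cdots\to A(-5)^8\to A(-4)^8\to A(-2)^{17}\to A(-1)^{20}\to A^7.$$
The shape $(2,2,2)$ is the one for which [SV, §5.2] shows that equivariant positivity fails in rank 4.

## 5. The cone of Betti tables

In this section $A$ has minimal multiplicity, and we prove the rest of Theorem 1.2. We write $\pi_\delta$ for the pure table with label $\delta$.

### 5.1. Coordinates

A **table** is a real array $(\beta_{i,j})$ with finitely many nonzero entries for each $i$, satisfying $\beta_{i+1,j+1}=c\beta_{i,j}$ for $i>r$. We use the coordinates
$$b_{i,j}=\beta_{i,j}\quad(i<r),\qquad b_{r,j}=\frac{\beta_{r+1,j+1}}{c},\qquad b_{r,j+1/2}=\beta_{r,j}-b_{r,j}.$$
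By Lemma 2.1, they are non-negative on Betti tables. By (3.4), the nonzero coordinates of $\pi_\delta$ are exactly the $b_{i,\delta_i}$ with $\delta_i<\infty$.

Define the Laurent polynomial
$$h_\beta(t)=(1+ct)\sum_{i<r}\sum_j(-1)^ib_{i,j}t^j+(-1)^r\sum_{j\in\mathbb Z}\big(b_{r,j}+(1+ct)\,b_{r,j+1/2}\big)t^j.\tag{5.1}$$
Summing a geometric series shows that a module with Betti table $\beta$ has Hilbert series $h_\beta(t)/(1-t)^r$. So it has finite length exactly when $(1-t)^r$ divides $h_\beta$.

In a chain of pure tables, the smallest has a nonzero coordinate that vanishes on all the others. Hence the tables in a chain are linearly independent.

Given a positive combination along a chain, its lowest nonzero coordinate for each $i$ determines the smallest label. The coefficient of that label is the largest one that can be subtracted while keeping all coordinates non-negative. By induction, *chain decompositions are unique*. Those of rational tables have rational coefficients.

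### 5.2. Inequalities

Call a label **finite** if none of its entries is $\infty$. The finite labels are the $\delta\in\mathbb Z^r\times\frac12\mathbb Z$ with $\delta_{i+1}\ge\delta_i+1$. A **step** is a change by 1 in a position $i<r$, or by $\frac12$ in position $r$.

Let $\delta$ be a finite label with $\delta_\tau=u$ and $\delta_{\tau+1}=u+2$ for some $\tau<r$. Obtain $\delta^+$ by raising $\delta_\tau$ one step, and $\delta^-$ by lowering $\delta_{\tau+1}$ one step. Let $z_1<\dots<z_{r-1}$ be the numbers $\lfloor\delta_i\rfloor$ with $i\ne\tau,\tau+1$, and put $z_r=\lceil\delta_r\rceil+1$. Take the corresponding complex $E$ from Corollary 4.2(2), and define
$$\ell(\beta)=\sum(-1)^{i-p}\,\beta_{i,j}\,\dim H^p(E)_{-j}.$$
The sum runs over the triples $(i,j,p)$ such that
$$i-p\ge2,\qquad\text{or}\qquad i-p\in\{0,1\}\ \text{ and }\ j\le u+i-p.\tag{5.2}$$
Only $j<z_r$ can contribute, so the sum is finite.

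**Proposition 5.1.** *The functional $\ell$ is non-negative on Betti tables and positive on $\pi_\delta$. It vanishes on $\pi_\gamma$ for every finite label $\gamma$ with $\gamma\le\delta^-$ or $\gamma\ge\delta^+$.*

*Proof.* Extend scalars to $K$. Let $F$ be the minimal resolution of a module $M$, and let $C$ be the internal degree 0 part of $F\otimes_AE$. This is a finite complex of finite-dimensional vector spaces. It is quasi-isomorphic to $(M\otimes_AE)_0$, so $H_n(C)=0$ for $n>0$.

Decompose $C$ according to the degree $j$ of the generators of $F$. The differential of $E$ preserves $j$. That of $F$ strictly lowers $j$, by minimality. Cancelling the differential of $E$ by Gaussian elimination gives a complex $D$ with the same homology as $C$, with
$$D_n=\bigoplus_jD_n^j,\qquad D_n^j=\bigoplus_{i-p=n}\operatorname{Tor}_i(M,K)_j\otimes H^p(E)_{-j},$$
and with a differential that strictly lowers $j$. Exactness in positive degrees gives $\sum_{n\ge2}(-1)^n\dim D_n=\dim\ker(D_1\to D_0)$. Therefore
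$$\ell(\beta(M))=\dim\ker(D_1\to D_0)-\dim D_1^{\le u+1}+\dim D_0^{\le u}.$$
This is non-negative, because $D_1^{\le u+1}$ maps into $D_0^{\le u}$.

Now consider $\pi_\gamma$, and a triple with $\beta_{i,j}\ne0$ and $H^p(E)_{-j}\ne0$. Then $z_p<j<z_{p+1}$, and $j=\lfloor\gamma_i\rfloor$ if $i\le r$.

Suppose that $\gamma\ge\delta^+$.

- If $i<\tau$, then $j\ge z_{i+1}$, so $p>i$.
- If $i\in\{\tau,\tau+1\}$, then $j>u+i-\tau$ and $p\ge\tau$.
- If $\tau+2\le i\le r$, then $j\ge z_{i-1}$. So $p\ge i-1$ and $j>u+1$.
- If $i>r$, then $\gamma_r$ is an integer and $j\ge\gamma_r+1\ge z_r$, which is impossible.

No such triple satisfies (5.2), so $\ell(\pi_\gamma)=0$. For $\gamma=\delta$ the same analysis applies except at $i=\tau$. There the triple $(\tau,u,\tau)$ contributes positively, since $z_\tau<u<z_{\tau+1}$.

Suppose that $\gamma\le\delta^-$.

- If $i\le\tau$, then $j\le u$ and $p\le i$.
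- If $i=\tau+1$, then $j\le u+1$ and $p\le\tau$.
- If $\tau+2\le i\le r$, then $j\le z_{i-1}$, so $p\le i-2$.
- If $i>r$, then $p\le r-1\le i-2$.

Every such triple satisfies (5.2). So if $M$ realizes a multiple of $\pi_\gamma$, then $\ell(\beta(M))$ is the Euler characteristic of $C$, which equals that of $(M\otimes E)_0$. By (5.1), $h_{\beta(M)}$ has degree at most $\lceil\gamma_r\rceil<z_r$. Since $M$ has finite length, $M_n=0$ for $n\ge z_r-r$. But $(M\otimes E^p)_0$ is a sum of copies of $M_{z_r-r+p}$. Hence $(M\otimes E)_0=0$. ∎

### 5.3. Modules of finite length

**Proposition 5.2.** *Let $\beta$ be a table such that $(1-t)^r$ divides $h_\beta$ and all coordinates $b_{i,j}$ and all functionals $\ell$ are non-negative on $\beta$. Then $\beta$ is a positive combination of pure tables along a chain of finite labels. In particular, this holds for the Betti table of a finite length module.*

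*Proof.* Choose $\rho$ and $w\ge0$ such that all nonzero coordinates of $\beta$ lie in the window
$$\rho+i\le j\le\rho+w+i\quad(i<r),\qquad\rho+r\le j\le\rho+w+r+\tfrac12\quad(i=r).$$
Let $U$ be the space of tables $v$ supported in this window with $(1-t)^r\mid h_v$. The window has $r(w+1)+2w+2$ coordinates. Divisibility imposes $r$ independent conditions, since $1+ct$ is a unit modulo $(1-t)^r$. So $\dim U=rw+2w+2$.

If $\gamma<\gamma'$ are finite labels, then raising $\gamma$ by one step in the last position where they differ gives a label that is at most $\gamma'$. So maximal chains in the window proceed by single steps and have $rw+2w+2$ elements. Each therefore gives a basis of $U$. By uniqueness of chain decompositions, the cones spanned by chains form a simplicial fan $\Sigma$ in $U$.

Consider a codimension one cone obtained by deleting $\delta$ from a maximal chain, and suppose that it lies in only one maximal cone. We claim that its span is cut out by a coordinate or by one of the functionals $\ell$.

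- Suppose $\delta$ is an end of the chain, or the steps before and after $\delta$ occur in the same position. Then some coordinate $b_{i,\delta_i}$ is nonzero on $\pi_\delta$ and on no other member of the chain.
- Otherwise the two steps occur in different positions and cannot be interchanged. So they occur in positions $\tau+1$ and $\tau$, in that order, and $\delta_{\tau+1}=\delta_\tau+2$. The neighbours of $\delta$ are then $\delta^-$ and $\delta^+$, and Proposition 5.1 applies.

In either case the functional is non-negative on $\beta$ and on all of $\Sigma$.

Suppose that $\beta$ is not in the support of $\Sigma$. Choose a general point $v$ inside a maximal cone. The last point of the segment from $v$ to $\beta$ that belongs to the support lies in the relative interior of a codimension one cone, and the segment crosses that cone transversally. The cone belongs to only one maximal cone, since two would lie on opposite sides of it. The functional found above is positive at $v$ and zero at the crossing point. So it is negative at $\beta$, a contradiction. ∎

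### 5.4. Arbitrary modules

*Proof of Theorem 1.2(2).* Call $j-i$ the **row** of $\beta_{i,j}$. By Lemma 2.1, $\beta(M)$ is supported in finitely many rows, say in rows at most $\rho$. For $n>\rho$, put $M^n=M/M_{>n}$.

Since $A$ is Koszul, $\beta(M^n)$ vanishes in rows greater than $n$. Since $\beta(M_{>n})$ vanishes in rows at most $n$, the long exact sequence of Tor shows that $\beta(M^n)$ agrees with $\beta(M)$ in rows less than $n$. So $\beta(M^n)$ is $\beta(M)$ plus a table supported in row $n$.

Decompose $\beta(M^n)$ by Proposition 5.2. For each label $\delta$ that occurs there is an $s\ge0$ such that positions $0,\dots,s$ lie in rows at most $\rho$ and all later positions lie in row $n$. Replace the later entries by $\infty$. This preserves the order on labels.

Only finitely many labels can result. The parts of the summands in rows at most $\rho$ are non-negative and add up to $\beta(M)$, so they are bounded. Pass to a subsequence of values of $n$ along which

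- the resulting list of labels is constant,
- for each summand, whether $\delta_r$ is an integer does not depend on $n$, and
- each of these bounded parts converges.

It suffices to show that each limit is a multiple of the pure table with the new label. This is clear if $s=r$.

Let $s<r$, and let $\beta_0,\dots,\beta_s$ be the first entries of the summand. For a polynomial $g$ of degree less than $s$, put
$$f(j)=g(j)\prod_{i=s+1}^r\Big(1-\frac{j}{n+i}\Big).$$
Since $\deg f<r$, the linear map $t^j\mapsto f(j)$ kills all multiples of $(1-t)^r$. Apply it to the Laurent polynomial $h$ of the summand if $\delta_r=n+r$, and to $h/(1+ct)$ if $\delta_r=n+r+\frac12$. The terms from positions beyond $s$ have exponents between $n+s+1$ and $n+r$, so they vanish. We get, respectively,
$$\sum_{i\le s}(-1)^i\beta_i\big(f(\delta_i)+cf(\delta_i+1)\big)=0\qquad\text{or}\qquad\sum_{i\le s}(-1)^i\beta_if(\delta_i)=0.$$

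As $n\to\infty$, we have $f\to g$. The operator $g(j)\mapsto g(j)+cg(j+1)$ is bijective on polynomials of degree less than $s$. So in both cases the limit satisfies $\sum_{i\le s}(-1)^i\beta_i\,g(\delta_i)=0$ for all such $g$. These are the Herzog–Kühl equations, whose solutions are the multiples of $\pi(\delta_0,\dots,\delta_s)$. This proves existence. Uniqueness and rationality were shown in §5.1.

Finally, we check that each $\pi_\delta$ is extremal. In a positive combination of pure tables equal to $\pi_\delta$, every label is obtained from $\delta$ by replacing a final segment, possibly empty, with $\infty$. A pure table whose label has $s+1$ finite entries comes from a module of codimension $s$. So its polynomial $h$ is $(1-t)^s$ times a Laurent polynomial that is positive at $t=1$. Comparing orders of vanishing at $t=1$ shows that only $\delta$ can occur. ∎

## 6. Rings of finite Cohen–Macaulay type

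One ring of finite Cohen–Macaulay type is covered neither by Theorem 1.2 nor by earlier work. It is a binary cubic, and we can treat all of these at once.

**Theorem 6.1.** *Let $A=\mathbf k[x,y]/(f)$, where $f$ is a cubic form not divisible by $x$, and let $\mathfrak m=(x,y)$. The cone of Betti tables over $A$ is spanned by the shifts of the tables of $A$ and of the modules*
$$A/(x^n),\qquad A/\mathfrak m^n,\qquad M_n=\operatorname{coker}\left(x^{n-1}\begin{pmatrix}x&y&0\\0&x&y\end{pmatrix}\right)\qquad(n\ge1).$$
*All of these have pure resolutions except $A/\mathfrak m=\mathbf k$.*

*Proof.* Put $B_m=\mathbf k[y]/(y^m)$, so that $A/(x)=B_3$. For a module $M$, let $N\subseteq\mathfrak mF_0$ be its first syzygy, and write
$$\overline N=N/xN=\bigoplus_j\bigoplus_{m=1}^3B_m(-j)^{n_{m,j}}.$$
Since $x$ is a nonzerodivisor on $N$, the table $\beta(M)$ is a linear function of the numbers $g_j=\beta_{0,j}$ and $n_{m,j}$. For the modules in the statement, these data are as follows.

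| module | $g_0$ | $\overline N$ |
|---|---|---|
| $A/(x^n)$ | 1 | $B_3(-n)$ |
| $M_n$ | 2 | $B_2(-n)^3$ |
| $A/\mathfrak m^n$, $n\ge2$ | 1 | $B_1(-n)^3$ |
| $\mathbf k$ | 1 | $B_1(-1)\oplus B_2(-1)$ |

To see this, compare Hilbert functions, using that $N$ is generated in a single degree in each case. The assertion about purity follows.

Put $\gamma_j=\sum_{l\le j}g_l$ and $\rho_j=\sum_{l\le j}(n_{1,l}+2n_{2,l}+3n_{3,l})$. We claim that
$$\rho_j\le3\gamma_{j-1},\qquad\rho_{j-1}+n_{1,j}-n_{2,j}\le3\gamma_{j-2}.\tag{6.1}$$

Let $Q\subseteq N$ be generated by the elements of degree at most $j$. Its rank over $\mathbf k[x]$ is $\dim Q/xQ$, which is at least $\rho_j$. It lies in the summand of $F_0$ generated in degrees at most $j-1$. This gives the first inequality.

Next, project $Q$ to the summand of $F_0$ generated in degree $j-1$. The kernel has rank at most $3\gamma_{j-2}$. The image is $AV$, where $V\subseteq A_1\otimes\mathbf k^{g_{j-1}}$ is the image of $N_j$. The space $A_1V/xV$ is a quotient of $y\overline N_j/y^2\overline N_{j-1}$, which has dimension $n_{2,j}+n_{3,j}$.

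Let $Z$ be the largest subspace with $A_1\otimes Z\subseteq V$. Using a complement of $Z$, write $V=(A_1\otimes Z)\oplus V'$. Since $A$ has no quadratic relations, an equation $xv+yv'=0$ with $v,v'\in V'$ forces $v=yz$ and $v'=-xz$ for some $z$. Then $z=0$, by maximality of $Z$. Hence $\dim A_1V/xV=\dim Z+\dim V'$, and
$$\operatorname{rank}AV\le3\dim Z+3\dim V'\le3(n_{2,j}+n_{3,j}).$$
Thus $\rho_j\le3\gamma_{j-2}+3(n_{2,j}+n_{3,j})$, which is the second inequality.

Now, in each degree $j$, pair as many summands $B_1(-j)$ as possible with summands $B_2(-j)$. Call these pairs and the remaining summands *blocks*. A block of degree $j$ may be assigned to generators of $F_0$ of degree at most $j-1$. The exception is an unpaired $B_1(-j)$, which may be assigned only to degrees at most $j-2$.

The blocks confined to degrees at most $i$ have total length
$$\rho_{i+1}+\max(0,\,n_{1,i+2}-n_{2,i+2}),$$
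and this is at most $3\gamma_i$ by (6.1). So we can assign all blocks greedily, in rational fractions, in such a way that each generator receives total length at most 3.

A block, together with one third as many generators as its length, has the data of a multiple of a shifted module in the table above. The one exception is a pair assigned to a degree below $j-1$, which we first split into its two summands. The unused generators contribute free modules. ∎

*Proof of Corollary 1.3.* By Eisenbud and Herzog [EH], $A$ is one of the following:

- a polynomial ring;
- $\mathbf k[x]/(x^m)$;
- $\mathbf k[x,y]/(xy(x+y))$;
- the coordinate ring of a nondegenerate quadric, three non-collinear points in the plane, a rational normal curve, the cubic surface scroll, or the Veronese surface.

The first case is [ES, BS2], and the second is [BBEG, Proposition 1.1]. The third is Theorem 6.1, after a change of coordinates; there $\beta(\mathbf k)$ cannot be omitted, because it spans an extremal ray and is not pure [BBEG, §1]. The remaining rings have minimal multiplicity, so Theorem 1.2 applies. ∎

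## References

[AJK] H. Ananthnarayan, O. Javadekar, R. Kumar, *Purity of extremal rays of Betti cones*, arXiv:2607.06394.

[AK] H. Ananthnarayan, R. Kumar, *Extremal rays of Betti cones*, J. Algebra Appl. 19 (2020).

[BBEG] C. Berkesch, J. Burke, D. Erman, C. Gibbons, *The cone of Betti diagrams over a hypersurface ring of low embedding dimension*, J. Pure Appl. Algebra 216 (2012), 2256–2268.

[BS1] M. Boij, J. Söderberg, *Graded Betti numbers of Cohen–Macaulay modules and the multiplicity conjecture*, J. Lond. Math. Soc. 78 (2008).

[BS2] M. Boij, J. Söderberg, *Betti numbers of graded modules and the multiplicity conjecture in the non-Cohen–Macaulay case*, Algebra Number Theory 6 (2012).

[DD] R. Dipper, S. Donkin, *Quantum $GL_n$*, Proc. London Math. Soc. 63 (1991).

[EE] D. Eisenbud, D. Erman, *Categorified duality in Boij–Söderberg theory and invariants of free complexes*, J. Eur. Math. Soc. 19 (2017), 2657–2695.

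[EFW] D. Eisenbud, G. Fløystad, J. Weyman, *The existence of equivariant pure free resolutions*, Ann. Inst. Fourier 61 (2011).

[EH] D. Eisenbud, J. Herzog, *The classification of homogeneous Cohen–Macaulay rings of finite representation type*, Math. Ann. 280 (1988).

[ES] D. Eisenbud, F.-O. Schreyer, *Betti numbers of graded modules and cohomology of vector bundles*, J. Amer. Math. Soc. 22 (2009).

[Fr] R. Fröberg, *Koszul algebras*, in Advances in Commutative Ring Theory, Lecture Notes in Pure and Appl. Math. 205 (1999), 337–350.

[GS] I. Gheorghita, S. V Sam, *The cone of Betti tables over three non-collinear points in the plane*, arXiv:1501.00207.

[IMW] S. B. Iyengar, L. Ma, M. E. Walker, *Lim Ulrich sequences and Boij–Söderberg cones of sheaves on projective varieties*, arXiv:2209.03498.

[KS] M. Kummini, S. V Sam, *The cone of Betti tables over a rational normal curve*, arXiv:1301.7005.

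[Mac] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[Mat] A. Mathas, *Iwahori–Hecke Algebras and Schur Algebras of the Symmetric Group*, Amer. Math. Soc., 1999.

[Ra] A. Ram, *Seminormal representations of Weyl groups and Iwahori–Hecke algebras*, Proc. London Math. Soc. 75 (1997).

[SV] S. V Sam, K. VandeBogert, *From total positivity to pure free resolutions*, arXiv:2408.10408.

[SW] S. V Sam, J. Weyman, *Pieri resolutions for classical groups*, arXiv:0907.4505.
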